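\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Regularity for anisotropic sigma models]{Regularity for Anisotropic Nonlinear Sigma Models in Two and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

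\begin{abstract}
We consider nonlinear sigma models whose kinetic term is a general smooth elliptic quadratic form in the derivative of the map. On a surface we show that every weak solution is smooth, for every closed target and without conformal invariance or any other structure condition. This remains true when the map is coupled to a vector spinor and a gravitino. In each dimension $m\ge3$ we construct a real analytic, positive definite model with stationary solutions that have arbitrarily small Morrey norm and are discontinuous everywhere.
\end{abstract}

\maketitle

\section{Introduction}

The nonlinear sigma models of field theory lead to elliptic systems with quadratic growth in the gradient. Weak solutions of such systems can be discontinuous even in the plane \cite{Fr73}, so regularity has to come from further structure. Weakly harmonic maps from surfaces are smooth \cite{He}, and stationary harmonic maps in dimension $m$ are smooth off a closed $\mathcal H^{m-2}$-null set \cite{Ev,Be}. Analogous theorems hold for Dirac-harmonic maps \cite{WX} and for the model with gravitino \cite{JKTWZ}. For the latter, Jost, Wu and Zhu \cite{JWZ} proved in higher dimensions that small Morrey norms imply smoothness. They deduced partial regularity of stationary solutions under additional assumptions on the spinor and the gravitino.

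In all this work the kinetic term is the Dirichlet energy. The principal part of the system is then the Laplacian, and the quadratic term has the antisymmetric structure found by Rivi\`ere \cite{Ri07,RS}. Both features are lost for an anisotropic kinetic term, such as the Oseen--Frank energy of liquid crystals. Anisotropy is also latent in the model with gravitino, since eliminating the gravitino by its algebraic equation adds a direction dependent quadratic form to $|d\phi|^2$. One would thus like to know how much of the regularity theory follows from the variational origin of the equations alone. We answer this question for quadratic kinetic terms depending smoothly on the point and on the value of the map.

The models are as follows. Let $M$ be an $m$-dimensional Riemannian manifold and $N\subset\R^K$ a closed submanifold. For $\phi\in W^{1,2}(M,N)$ consider the action $\int_ML(x,\phi,d\phi)$, where
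\begin{equation}\label{eq:L}
L(x,y,p)=A(x,y)(p,p)+B(x,y)(p)+W(x,y),\qquad p\in T^*_xM\otimes T_yN .
\end{equation}
The quadratic form $A$, the linear form $B$ and the function $W$ are smooth in $(x,y)$. We only assume the Legendre--Hadamard condition
\begin{equation}\label{eq:LH}
A(x,y)(\xi\otimes X,\xi\otimes X)>0\qquad\text{for }\xi\ne0,\ X\neq0 .
\end{equation}
A \emph{weak solution} is a critical point for the variations $\Pi_N(\phi+t\varphi)$, where $\varphi\in C_c^\infty(M,\R^K)$ and $\Pi_N$ is the nearest point projection. It is \emph{stationary} if it is also critical for domain variations.

\begin{thm}\label{thm:2d}
Let $m=2$ and let $L$ satisfy \eqref{eq:L} and \eqref{eq:LH}. Then every weak solution is smooth.
\end{thm}

For minimizers of positive definite problems this goes back to Morrey \cite{Mo}. For critical points it is known in the conformally invariant case, where $L$ is a Dirichlet energy plus the pullback of a two-form, by the work of H\'elein \cite{He}, Chon\'e \cite{Ch} and Rivi\`ere \cite{Ri07}. The last of these needs less smoothness of the coefficients than we assume. We know of no earlier theorem for general $A$; see \cite{Fr75,BF} for discussion and for irregular solutions of related problems. Theorem \ref{thm:2d} covers the planar Oseen--Frank energy with arbitrary positive Frank constants. It also covers bounded extremals of the classical integrals $\int A^{\al\be}_{ij}(x,u)\p_\al u^i\p_\be u^j$, since a bounded set can be placed in a large torus.

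The proof tolerates the couplings of the supersymmetric model. Let $M$ be a spin surface and $\chi$ a smooth gravitino. In the notation of \cite{JKTWZ,JWZ}, put
\[
\mathbb A_L(\phi,\psi)=\int_M L(x,\phi,d\phi)+\langle\psi,\slashed D\psi\rangle-4\langle(1\otimes\phi_*)Q\chi,\psi\rangle-|Q\chi|^2|\psi|^2-\tfrac16R(\psi),
\]
where $\psi$ is a spinor with values in $\phi^*TN$. The action studied there is the case $L=|d\phi|^2$.

\begin{thm}\label{thm:grav}
Let $m=2$ and let $L$ be as in Theorem \ref{thm:2d}. Then every weak solution $(\phi,\psi)\in W^{1,2}\times(W^{1,4/3}\cap L^4)$ of the Euler--Lagrange equations of $\mathbb A_L$ is smooth.
\end{thm}

In higher dimensions, minimizers of positive definite quadratic integrals are partially regular \cite{GG}. In view of Theorem \ref{thm:2d} one might expect the same for stationary solutions, or at least smoothness under a small Morrey norm. Both statements fail, even if the two hypotheses are imposed together.

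\begin{thm}\label{thm:counter}
For each $m\ge3$ there are $n\in\mathbb N$ and a real analytic, positive definite Lagrangian $L=A(y)(p,p)$ for maps from the flat torus $\T^m$ to $N=(S^1)^n$ with the following property. For every $\ep>0$ there is a stationary solution $\phi$ with
\[
\sup_{x\in\T^m,\ 0<r\le1}\ r^{2-m}\int_{B_r(x)}|d\phi|^2\le\ep
\]
which does not agree almost everywhere with a continuous map on any nonempty open set.
\end{thm}

Taking $\psi=0$ and $\chi=0$, we see that none of the three regularity theorems of \cite{JWZ} extends to general $L$. The everywhere discontinuous harmonic maps of Rivi\`ere \cite{Ri95} are not stationary. The singular sets of stationary harmonic maps constructed recently by Jiang, Li and Yu \cite{JLY} have dimension $m-2$ but are, necessarily, $\mathcal H^{m-2}$-null. The nowhere $C^1$ critical points of \cite{MS} are Lipschitz and belong to a nonconvex integrand.

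Both results rest on the same object. In dimension two, the harmonic mean of the symbol of $A$ over the unit circle is a Riemannian metric on $N$. In a Coulomb frame for this metric, the quadratic term of the equation has mean zero in a suitable sense, and we prove a compensation inequality for such terms. Its ancestor is the inequality $|\int_{\R^2}(v_{x_1}^2-v_{x_2}^2)|\le C\|\Delta v\|_{L^1}^2$ of Maz'ya and Shaposhnikova \cite{MaSh}. In dimension three, every two-plane of the domain gives its own metric on $N$. Switching between them drives a Nash iteration \cite{Na}, whose building blocks are logarithmic versions of the concentrated Mikado fields of \cite{DS,MoSz}.

The example is strongly anisotropic, and we do not know whether stationary solutions are partially regular for $L$ close to the Dirichlet energy. Nor do we treat the model with eliminated gravitino, whose kinetic term depends on $\psi$.

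Section \ref{sec:2d} contains the proofs of Theorems \ref{thm:2d} and \ref{thm:grav}. The construction for Theorem \ref{thm:counter}, which is logically independent of them, occupies Section \ref{sec:3d}.

\section{Regularity of weak solutions in dimension two}\label{sec:2d}

The question is local. We therefore work on a disc $D\subset\R^2$, with coefficients smooth on $\overline D$, and absorb the volume element into $L$. We write $\|\cdot\|_p$ and $\|\cdot\|_{p,q}$ for Lebesgue and Lorentz norms.

Write $A(p,p)=A^{\al\be}p_\be\cdot p_\al$ with endomorphisms $A^{\al\be}=(A^{\be\al})^T$ of $T_yN$. We extend them to $\R^K$ by letting them act as $\delta^{\al\be}$ on the normal space. Let $\pi(y)$ be the projection onto $T_yN$, and let $D_X$ be the derivative along $X\in T_yN$. The Euler--Lagrange equation has the form
\begin{equation}\label{eq:EL}
\int_D A\na\phi\cdot\na\eta+\tfrac12(D_\eta A)\na\phi\cdot\na\phi=\int_D f\cdot\eta+V\cdot\na\eta
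\end{equation}
for all compactly supported $\eta\in W^{1,2}\cap L^\infty$ with $\eta\in T_\phi N$ almost everywhere. To include the spinor later, we only assume
\begin{equation}\label{eq:low}
|f|\le b(1+|\na\phi|),\qquad |V|\le b,\qquad b\in L^p(D)\ \text{ for all }p<\infty .
\end{equation}
For the action \eqref{eq:L} this holds with a constant $b$.

For a field $a$ of linear maps of $\R^2\otimes\R^K$, written $(aw)^\al=a^{\al\be}w_\be$, put
\[
\hat a(x,\theta)=a^{\al\be}(x)\xi_\al\xi_\be,\qquad \xi=(\cos\theta,\sin\theta).
\]
Equivalently $\hat a=j^Taj$, where $j(\theta)X=\xi\otimes X$.

\begin{Def}
We call $a$ \emph{elliptic} if $\hat a$ is invertible with uniformly bounded inverse. A second such field $H$ is \emph{neutral} for $a$ if
\[
\int_0^{2\pi}\hat a^{-T}\hat H\,\hat a^{-1}\,d\theta=0\qquad\text{for almost every }x.
\]
\end{Def}

No symmetry of $a$ is required. We first rewrite \eqref{eq:EL}, using H\'elein's moving frame technique for a suitable metric. We need the following consequence of \cite{CLMS}.

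\begin{lemma}[{\cite[Theorem 3.4.1]{He}}]\label{lem:wente}
If $g_1,g_2\in W^{1,2}(D)$ and $\Delta\varphi=*(dg_1\wedge dg_2)$ with $\varphi=0$ on $\p D$, then $\na\varphi\in L^{2,1}(D)$.
\end{lemma}

\begin{prop}\label{prop:structure}
Let $\phi\in W^{1,2}(D,N)$ satisfy \eqref{eq:EL} and \eqref{eq:low}. Then there are $a,H^1,\dots,H^K\in W^{1,2}\cap L^\infty(D)$, with $a$ elliptic and each $H^i$ neutral for $a$, such that
\begin{equation}\label{eq:system}
-\dv(a\na\phi)^i=H^i\na\phi\cdot\na\phi+g^i+\dv V_0^i,\qquad |g|\le\omega|\na\phi|+f_0,
\end{equation}
where $\omega\in L^{2,1}_{loc}$, $f_0\in L^{3/2}$ and $V_0\in L^3$.
\end{prop}

\begin{proof}
Define
\[
G(x,y)=\frac1{2\pi}\int_0^{2\pi}\hat A(x,y,\theta)^{-1}d\theta,\qquad h=G^{-1}.
\]
By \eqref{eq:LH} these matrices are symmetric and positive definite. They commute with $\pi$ and are the identity on the normal space. For fixed $x$, $h$ is thus a Riemannian metric on $N$. On $N\times\R^K=TN\oplus T^\perp N$ take the direct sum of its Levi-Civita connection and the normal connection, and write it as $D_X+\Gamma(X)$. It preserves $h$, has no torsion on $TN$, and commutes with $\pi$. The first two properties read
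\begin{equation}\label{eq:LC}
D_XG=-G\Gamma(X)^T-\Gamma(X)G,\qquad \Gamma(X)Y=\Gamma(Y)X\quad(X,Y\in T_yN).
\end{equation}
Put $H_X=\frac12(D_XA-\Gamma(X)^TA-A\Gamma(X))$, with $\Gamma(X)$ acting on the factor $\R^K$. Since $\hat A^{-1}(D_X\hat A)\hat A^{-1}=-D_X(\hat A^{-1})$, we have
\[
\frac1{2\pi}\int_0^{2\pi}\hat A^{-1}\hat H_X\hat A^{-1}d\theta=-\tfrac12\big(D_XG+G\Gamma(X)^T+\Gamma(X)G\big)=0 .
\]
So $H_X$ is neutral for $A$. By the second identity in \eqref{eq:LC}, the integrand on the left of \eqref{eq:EL} equals
\begin{equation}\label{eq:cov}
A\na\phi\cdot\big(\na\eta+\Gamma(\na\phi)\eta\big)+H_\eta\na\phi\cdot\na\phi .
\end{equation}

Next let $S=G^{1/2}$. As $S^ThS=I$, the matrices $\Omega(X)=S^{-1}(D_XS+\Gamma(X)S)$ are antisymmetric. Along $\phi$ we get a one-form $\Omega=\Omega_i(x,\phi)\,d\phi^i$ with smooth $\Omega_i$. Choose $P\in W^{1,2}(D,SO(K))$ minimizing $\int_D|dP+\Omega P|^2$, which exists by the direct method. The variations $Pe^{t\xi}$ show that $\vartheta=P^T(dP+\Omega P)$ is divergence free. Moreover
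\[
d\vartheta=dP^T\wedge dP+d(P^T\Omega_iP)\wedge d\phi^i
\]
is a sum of Jacobians of $W^{1,2}$ functions. Writing $\vartheta=*d\varphi$, Lemma \ref{lem:wente} and interior regularity of harmonic functions give $\vartheta\in L^{2,1}_{loc}$. The frame $E=S(x,\phi)P$ and its inverse lie in $W^{1,2}\cap L^\infty$, and
\[
Y:=dE+\Gamma(d\phi)E=E\vartheta+(d_xS)P\in L^{2,1}_{loc}.
\]

Now take $\eta=\pi(\phi)E\zeta$ with $\zeta\in C_c^\infty(D,\R^K)$. The connection commutes with $\pi$ and $A\na\phi$ is tangent to $N$, so \eqref{eq:cov} becomes
\[
E^TA\na\phi\cdot\na\zeta+A\na\phi\cdot Y\zeta+H_{\pi E\zeta}\na\phi\cdot\na\phi .
\]
This gives \eqref{eq:system} with $a=E^TA$ and $H^i=-H_{\pi Ee_i}$, the terms $f_0$ and $V_0$ coming from \eqref{eq:low}. Neutrality is preserved because $\hat a^{-1}=\hat A^{-1}E^{-T}$ and $E$ does not depend on $\theta$.
\end{proof}

To analyse \eqref{eq:system} we use a small symbolic calculus. It is based on the Calder\'on--Zygmund expansion in spherical harmonics, as used for discontinuous coefficients in \cite{CFL}. Let $\X$ be the Banach algebra of functions on $\R^2$ with finite norm $\|c\|_\X=\|c\|_\infty+\|\na c\|_2$.

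Let $R_n$ be the Fourier multiplier $e^{in\theta}$, where $\theta=\arg\xi$. It is unitary on $L^2$. By Mikhlin's theorem and interpolation, its norm on $L^{2,\infty}$ grows at most polynomially in $n$. For $n\ne0$ the kernels of $R_n$ and $R_n\Delta^{-1}$ are \cite[Chapter IV]{SW}
\begin{equation}\label{eq:kernels}
\text{p.v.}\ \frac{i^{|n|}|n|}{2\pi}\frac{e^{in\arg x}}{|x|^2}\qquad\text{and}\qquad k_n(x)=-\frac{i^{|n|}}{2\pi|n|}e^{in\arg x}.
\end{equation}
Put also $k_0=\frac1{2\pi}\log|x|$. The decisive fact is that $k_n$ is bounded for $n\neq0$. For all $n$ we have $|\na k_n|\le C/|x|$ and $|\na^2k_n|\le C(1+|n|)/|x|^2$.

\begin{lemma}\label{lem:comm}
For $c\in\X$ and $w\in L^2$ we have $\|[c,R_n]w\|_2\le C|n|\,\|\na c\|_2\|w\|_{2,\infty}$.
\end{lemma}

\begin{proof}
For Lebesgue points $x,y$ of $c$,
\[
|c(x)-c(y)|\le C\int_{|z-x|<2|x-y|}|\na c(z)|\Big(\frac1{|x-z|}+\frac1{|y-z|}\Big)dz .
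\]
In this integral $|x-z|$ and $|y-z|$ are at most $3|x-y|$. Hence
\[
\frac{|c(x)-c(y)|}{|x-y|^2}\le C\int_{\R^2}\frac{|\na c(z)|}{|x-z|^{3/2}|y-z|^{3/2}}\,dz .
\]
Let $J$ be convolution with $|x|^{-3/2}$, which maps $L^{2,q}$ to $L^{4,q}$ \cite{ON}. For $\zeta\in L^2$, \eqref{eq:kernels} and H\"older's inequality in Lorentz spaces give
\[
\int|\zeta|\,|[c,R_n]w|\le C|n|\int|\na c|\;J|\zeta|\;J|w|\le C|n|\,\|\na c\|_2\,\big\|J|\zeta|\big\|_{4,2}\,\big\|J|w|\big\|_{4,\infty},
\]
and the lemma follows.
\end{proof}

A \emph{symbol} is a smooth map $\theta\mapsto p(\cdot,\theta)$ from the circle to matrices with entries in $\X$. Its Fourier coefficients $p_n$ decay rapidly in $\X$, and $\Op(p)=\sum p_n(x)R_n$ is bounded on $L^2$ and on $L^{2,\infty}$. For two symbols,
\[
\Op(p)\Op(p')-\Op(pp')=\sum_{n,l}p_n[R_n,p'_l]R_l .
\]
So Lemma \ref{lem:comm} gives, for an absolute integer $l_0$,
\begin{equation}\label{eq:comp}
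\|\Op(p)\Op(p')w-\Op(pp')w\|_2\le C(p)\sup_{\theta,\ l\le l_0}\|\na_x\p_\theta^lp'\|_2\ \|w\|_{2,\infty},
\end{equation}
where $C(p)$ depends on finitely many $\theta$-derivatives of $p$ in $L^\infty$. The projection onto gradients is $\PP=\Op(jj^T)$. If $a\in\X$ is elliptic, then $\hat a^{-1}$ is a symbol.

For an open set $U\subset\R^2$ and $\sigma\in L^2(U)$ define
\[
[\sigma]_U=\sup\Big\{\int\sigma\cdot\na\zeta:\ \zeta\in C_c^\infty(U,\R^K),\ \|\zeta\|_\X\le1\Big\}.
\]
By the Hahn--Banach theorem there are a measure $\mu$ and a field $V$ such that
\begin{equation}\label{eq:HB}
\dv\sigma=\mu+\dv V\ \text{ in }U,\qquad |\mu|(U)\le[\sigma]_U,\quad \|V\|_2\le[\sigma]_U .
\end{equation}
The next estimate is the main step.

\begin{prop}\label{prop:compens}
Let $a,H\in\X$, with $a$ elliptic and $H$ neutral for $a$. For every compactly supported $v\in W^{1,2}(\R^2,\R^K)$,
\[
\Big|\int H\na v\cdot\na v\Big|\le C\|H\|_\X\|\na v\|_2\big(\|\na v\|_{2,\infty}+[a\na v]_{\R^2}\big).
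\]
The constant depends only on $K$, $\|a\|_\X$ and $\|\hat a^{-1}\|_\infty$.
\end{prop}

\begin{proof}
Assume $\|H\|_\X=1$. Put $w=\na v$, $\sigma=aw$ and $\delta=\|w\|_{2,\infty}+[\sigma]_{\R^2}$, so that $\delta\le C\|w\|_2$. We write $\equiv$ for equality up to a term of $L^2$ norm at most $C\delta$.

Take $\mu$ and $V$ from \eqref{eq:HB} with $U=\R^2$. By neutrality, the symbol $q=\hat a^{-T}\hat H\hat a^{-1}$ has $q_0=0$. Define
\[
\eta=\sum_{n\ne0}q_n(x)\,(k_n*\mu).
\]
We have $\|k_n*\mu\|_\infty\le C\delta$, and taking Fourier transforms gives $\na(k_n*\mu)=R_n\PP(\sigma-V)$. Therefore $\|\eta\|_\infty\le C\delta$ and
\[
\na\eta=\Op(jqj^T)(\sigma-V)+\sum_{n\neq0}(\na q_n)(k_n*\mu)\equiv\Op(jqj^T)\sigma .
\]
In particular $\|\eta\|_\X\le C\|w\|_2$. Since $w=\PP w$, repeated use of \eqref{eq:comp} yields
\[
\PP(a^T\na\eta)\equiv\Op\big(jj^Ta^Tj\,q\,j^Tajj^T\big)w=\Op(j\hat Hj^T)w\equiv\PP(Hw).
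\]
Pairing with $w=\PP w$, we find
\[
\Big|\int Hw\cdot w-\int\na\eta\cdot\sigma\Big|\le C\delta\|w\|_2 .
\]
Finally, cutting off and mollifying $\eta$ gives $|\int\na\eta\cdot\sigma|\le C\|\eta\|_\X[\sigma]_{\R^2}\le C\delta\|w\|_2$.
\end{proof}

\begin{thm}\label{thm:holder}
Let $\phi\in W^{1,2}(D,\R^K)$ solve \eqref{eq:system}, with coefficients as in Proposition \ref{prop:structure}. Then $\phi$ is locally H\"older continuous.
\end{thm}

\begin{proof}
For a disc $U$ consider the scale invariant quantity
\[
\Phi(U)=\|\na\phi\|_{L^{2,\infty}(U)}+[a\na\phi]_U .
\]
Let $\ep\in(0,1)$. On every sufficiently small disc $B_r(x_0)$ centered in a given compact set, the $L^2$ norms of $\na\phi$, $\na a$, $\na H^i$ and the $L^{2,1}$ norm of $\omega$ are at most $\ep$. Also $e:=\|f_0\|_{L^1(B_r)}+\|V_0\|_{L^2(B_r)}\le Cr^{1/3}$. We claim that for $0<s\le1/8$,
\begin{equation}\label{eq:decay}
\Phi(B_{sr}(x_0))\le C(s+\ep)\Phi(B_r(x_0))+Ce,
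\end{equation}
with $C$ independent of $s,\ep,r,x_0$.

Rescale to $B_1$ and write $\Phi=\Phi(B_1)$. Extend $a$ and $H^i$ to $\R^2$ by the inversion $x\mapsto x/|x|^2$. This keeps all pointwise conditions and doubles the Dirichlet integrals. Fix $\rho\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Put $v=\rho(\phi-\bar\phi)$ and $\sigma=a\na v$, where $\bar\phi$ is the mean over $B_1$. By the Sobolev--Poincar\'e inequality, $\|\phi-\bar\phi\|_{L^2(B_1)}\le C\|\na\phi\|_{L^1(B_1)}\le C\Phi$. Moreover
\[
\int\sigma\cdot\na\zeta=\int a\na\phi\cdot\na(\rho\zeta)-a\na\phi\cdot(\na\rho\otimes\zeta)+a\big(\na\rho\otimes(\phi-\bar\phi)\big)\cdot\na\zeta .
\]
Hence
\[
\|\na v\|_2\le C\ep,\qquad \|\na v\|_{2,\infty}+[\sigma]_{\R^2}+\|\sigma\|_1\le C\Phi .
\]
Test \eqref{eq:system} with $\zeta\in C_c^\infty(B_{1/2},\R^K)$. The field $\zeta_iH^i$ is neutral, so Proposition \ref{prop:compens} applies to it. Also $\|g\|_{L^1(B_1)}\le C\ep\Phi+e$ by the duality of $L^{2,1}$ and $L^{2,\infty}$. We obtain
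\begin{equation}\label{eq:flux}
[a\na\phi]_{B_{1/2}}=[\sigma]_{B_{1/2}}\le C\ep\Phi+Ce=:\delta .
\end{equation}

It remains to estimate $\na\phi$. Write $\hat a^{-1}=\sum p_ne^{in\theta}$. Apply \eqref{eq:comp} with $p=j\hat a^{-1}j^T$ and $p'=ajj^T$, noting that $pp'=jj^T$. Up to an error of $L^2$ norm at most $C\ep\Phi$, this gives
\[
\na v=\Op(j\hat a^{-1}j^T)\sigma=\sum_np_n(x)\,(\na k_n*\dv\sigma).
\]
Split $\dv\sigma$ with the cutoff $\rho_1=\rho(2\,\cdot)$. By \eqref{eq:HB} and \eqref{eq:flux}, we have $\rho_1\dv\sigma=\mu+\dv V$ with compactly supported $\mu,V$ satisfying $|\mu|(\R^2)+\|V\|_2\le C\delta$. This part contributes at most $C\delta$ in $L^{2,\infty}$. The remaining part vanishes in $B_{1/4}$. After an integration by parts, its contribution is bounded pointwise in $B_{1/8}$ by $C\|\sigma\|_1\le C\Phi$. Thus
\[
\|\na\phi\|_{L^{2,\infty}(B_s)}\le Cs\Phi+C\ep\Phi+C\delta,
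\]
which together with \eqref{eq:flux} proves \eqref{eq:decay}.

Choose $s$ and $\ep$ with $C(s+\ep)\le\frac12$ and iterate. Locally uniformly, $\Phi(B_r)\le Cr^\gamma$ for some $\gamma>0$. Hence $\int_{B_r}|\na\phi|\le Cr^{1+\gamma}$, and Morrey's Dirichlet growth theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
We first show that \eqref{eq:EL} and \eqref{eq:low} imply $\phi\in W^{1,p}_{loc}$ for all $p<\infty$. By Proposition \ref{prop:structure} and Theorem \ref{thm:holder}, $\phi$ is locally in $C^{0,\gamma}$ for some $\gamma\in(0,\frac12)$. In a chart of $N$ the equation becomes
\[
-\dv(A(x,\phi)\na\phi)=g+\dv V,\qquad |g|\le C(1+b^2+|\na\phi|^2),\quad|V|\le Cb,
\]
with H\"older continuous coefficients satisfying \eqref{eq:LH}. Test with $\rho^2(\phi-\phi(x_0))$, where $\rho$ is a cutoff for $B_r(x_0)$ in $B_{2r}(x_0)$. Use G{\aa}rding's inequality for the coefficients frozen at $x_0$, and absorb the quadratic terms by the small oscillation of $\phi$. This gives $\int_{B_r}|\na\phi|^2\le Cr^{2\gamma}$, and so $\int_{B_r}|g|\le Cr^{2\gamma}$.

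After localizing $g$, the convolution of $|g|$ with $|x|^{-1}1_{\{r<|x|<2r\}}$ is $O(r)$ in $L^1$ and $O(r^{2\gamma-1})$ in $L^\infty$. Interpolating and summing over dyadic $r$, we see that $g$ is locally the divergence of an $L^p$ field for some $p>2$. The linear $L^p$ theory \cite[Chapter 7]{GM} gives $\na\phi\in L^p_{loc}$. If $p<4$, then $g\in L^{p/2}_{loc}$ improves $p$ to $2p/(4-p)$, which doubles $\frac12-\frac1p$. If $p\geq4$, it gives every finite exponent. So finitely many steps prove the claim.

For the action \eqref{eq:L}, $V$ is a smooth function of $(x,\phi)$ and $g$ is a smooth function of $(x,\phi,\na\phi)$. Schauder theory \cite[Chapter 5]{GM} now gives $\phi\in C^{1,\al}_{loc}$, and then smoothness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grav}]
The spinor equation does not involve $L$. In isothermal coordinates it reads
\[
\slashed\p\psi=\mathcal A\psi+\mathcal B,\qquad |\mathcal A|\le C(1+|\na\phi|+|\psi|^2),\quad |\mathcal B|\le C|\na\phi|,
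\]
see \cite[Section 2]{JWZ}. By \cite[Lemma 6.1]{JKTWZ}, an $L^4$ solution of such a system on the unit disc with $\mathcal B\in L^2$ lies in $L^p_{loc}$, provided $\|\mathcal A\|_2\le\ep_0(p)$. Rescaling small discs, we get $\psi\in L^p_{loc}$ for all $p<\infty$.

In the equation for $\phi$, the spinor adds to $V$ a term linear in $\psi$. It adds to $f$ terms bounded by $C(1+|\psi|^4)(1+|\na\phi|)$. Thus \eqref{eq:low} holds locally, and the preceding proof gives $\phi\in W^{1,p}_{loc}$ for all $p$. The spinor equation then gives $\psi\in W^{1,p}_{loc}$ for all $p$, and hence $\phi\in C^{1,\al}_{loc}$. Schauder estimates, applied alternately to the two equations, finish the proof.
\end{proof}

\section{Failure of partial regularity for stationary solutions}\label{sec:3d}

It suffices to prove Theorem \ref{thm:counter} for $m=3$. For $m>3$ one adds $\sum_{\al>3}|\p_\al\phi|^2$ to the Lagrangian and takes $\phi$ independent of the new variables. We work on $\T^3=\R^3/\mathbb Z^3$.

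For a $3\times3$ matrix $Z$ with Frobenius norm $|Z|$, put $\Theta(Z)=2\tr Z-|Z|$. This function is positively homogeneous, superadditive and $5$-Lipschitz. For a unit vector $e$ we have $\Theta(e\otimes e)=1$ and $\Theta(-e\otimes e)=-3$.

\begin{lemma}\label{lem:cone}
There are invertible matrices $B_1,\dots,B_n$, with $B_k^{-1}$ having integer entries, and linear functionals $\lambda_1,\dots,\lambda_n$ such that
\[
Z=\sum_k\lambda_k(Z)P_k\quad\text{for all }Z,\qquad P_k:=B_k(e_3\otimes e_3)B_k^{-1},
\]
and $\lambda_k(Z)>0$ for all $k$ whenever $\Theta(Z)>0$.
\end{lemma}

\begin{proof}
The projections of rank one are the matrices $v\otimes\xi$ with $\xi\cdot v=1$. If $Z\mapsto\tr(YZ)$ is bounded below on them, then $\xi\cdot Yv=0$ whenever $\xi\cdot v=0$, so $Y$ is a multiple of $I$. Their convex hull is therefore the whole hyperplane $\{\tr Z=1\}$. By density the same holds for the rational ones, each of which has the form $P_k$. In this hyperplane choose a simplex whose interior contains the compact set $\{\Theta\ge0\}$. Write its vertices as convex combinations, with positive weights, of finitely many $P_k$, and use barycentric coordinates.
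\end{proof}

Our maps will be $\phi=(e^{iu^1},\dots,e^{iu^n})$ with $u\colon\T^3\to\R^n$. The Lagrangian is
\begin{equation}\label{eq:model}
L=\sum_{k=1}^na_k(u^k)\na u^k\cdot\na u^k,\qquad a_k(s)=B_k\diag\big(1,e^{\kappa(1+\cos s)},e^{\kappa(1-\cos s)}\big)B_k^T,
\end{equation}
with a constant $\kappa>0$ fixed in \eqref{eq:kappa} below. For a function $v$ put
\begin{align*}
f_k(v)&=\dv(a_k(v)\na v)-\tfrac12a_k'(v)\na v\cdot\na v,\\
T_k(v)&=(a_k(v)\na v\cdot\na v)I-2a_k(v)\na v\otimes\na v,
\end{align*}
and let $T(u)=\sum_kT_k(u^k)$. The divergence of a matrix field is taken column by column. The map $\phi$ is a stationary solution exactly when $f_k(u^k)=0$ for all $k$ and $\dv T(u)=0$, in the sense of distributions.

We measure errors by two norms on continuous fields:
\begin{align*}
\|g\|_\M&=\sup_{x,\ 0<r\le1}\frac1r\int_{B_r(x)}|g|,\\
\|g\|_*&=\inf\big\{\|\tr Z\|_\M:\ Z\text{ smooth},\ \dv Z=0,\ \Theta(Z)\ge|g|\big\}.
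\end{align*}
Both are subadditive and monotone in $|g|$, and $\|g\|_\M\le2\|g\|_*\le C\|g\|_\infty$. If $g\ge0$ is smooth and constant in the direction of a unit vector $e$, then the choice $Z=g\,e\otimes e$ shows that
\begin{equation}\label{eq:mikado}
\|g\|_*\le\|g\|_\M .
\end{equation}

Fix now an index $k$ and a sign $\pm$. We use the coordinates $y=B_k^{-1}x$, with $y_2$ and $y_3$ interchanged if the sign is $-$. In them $a_k$ is diagonal, and its upper $2\times2$ block is
\[
b(s)=\diag(1,e^{\kappa(1\pm\cos s)}).\qquad\text{Put}\quad h(s)=\sqrt{\det b(s)}.
\]
The tensor $T_k$ transforms by conjugation, which preserves the condition of zero divergence. Let $P$ be the projection onto the $y_3$-axis along the $(y_1,y_2)$-plane, so that $P=P_k$ for the sign $+$. Let $e$ be a unit vector along that axis.

For $1/\ell\in\mathbb N$, the fast variable $z=z(x)=(y_1,y_2)/\ell\in\T^2$ is well defined on $\T^3$. For $\nu\ge0$ on $\T^2$,
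\begin{equation}\label{eq:tube}
\frac1r\int_{B_r}\nu(z(x))\,dx\le C(r+\ell)^2\int_{\T^2}\nu .
\end{equation}
A \emph{density} is a smooth nonnegative function on $\T^2$ with integral $1$. A family of fields $g_\ell$ is \emph{negligible} if $|g_\ell(x)|\le\nu_\ell(z(x))$ with smooth $\nu_\ell$ and $\int\nu_\ell\to0$ as $\ell\to0$. Then $\|g_\ell\|_*\to0$ by \eqref{eq:mikado} and \eqref{eq:tube}. If $G_\ell(x,z)$ is continuous and $\int\sup_x|G_\ell|\,dz\to0$, then $G_\ell(x,z(x))$ is negligible.

\begin{lemma}\label{lem:div}
Let $X_\ell(x,z)$ be smooth vector fields whose $y$-components satisfy $\p_{z_1}X^1_\ell+\p_{z_2}X^2_\ell=0$. Suppose that $\int\|X_\ell(\cdot,z)\|_{C^1}dz$ is bounded, and let $\bar X_\ell$ be the mean over $z$. Then $X_\ell(x,z(x))-\bar X_\ell(x)$ is the sum of a smooth divergence free field and a negligible one.
\end{lemma}

\begin{proof}
Put $\Psi=\Delta_z^{-1}(X_\ell-\bar X_\ell)$ and $Y^{\al\be}=\p_{z_\be}\Psi^\al-\p_{z_\al}\Psi^\be$, with the convention $\p_{z_3}=0$. Then $\p_{z_\be}Y^{\al\be}=X_\ell^\al-\bar X_\ell^\al$. The gradient of the Green function of $\T^2$ is integrable, so $\int\|Y(\cdot,z)\|_{C^1}dz$ is bounded. Since $Y$ is antisymmetric, the field $\p_{y_\be}[\ell\,Y^{\al\be}(x,z(x))]$ is divergence free. It differs from $X_\ell^\al-\bar X_\ell^\al$ by $\ell$ times slow derivatives of $Y$.
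\end{proof}

\begin{lemma}\label{lem:osc}
Let $\mu_0,\mu\ge0$ be continuous on $\T^3$, and let $\omega_\ell$ be arbitrary densities. Then
\[
\limsup_{\ell\to0}\|\mu_0+\mu\,\omega_\ell(z)\|_\M\le\|\mu_0+\mu\|_\M,\qquad
\limsup_{\ell\to0}\|\mu_0+\mu\,\omega_\ell(z)\|_*\le\|\mu_0+3\mu\|_* .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tube}, balls of radius $r\le r_1$ contribute at most $C(r_1+\ell)^2$ to the first norm. The measures $\omega_\ell(z(x))dx$ converge weakly to $dx$, so $\int_{B_r}\mu(\omega_\ell-1)\to0$ uniformly over balls with $r_1\le r\le1$. Letting $r_1\to0$ gives the first inequality.

For the second we may assume that $\mu$ is smooth. Let $Z$ be divergence free with $\Theta(Z)\ge\mu_0+3\mu$. By Lemma \ref{lem:div}, there is $R_\ell$ with $|R_\ell|\le\nu_\ell(z)$ and $\int\nu_\ell\to0$ such that
\[
Z_\ell=Z+\mu(\omega_\ell(z)-1)\,e\otimes e+R_\ell+5\nu_\ell(z)\,e\otimes e
\]
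is divergence free. By the properties of $\Theta$, we have $\Theta(Z_\ell)\ge\Theta(Z)-3\mu+\mu\omega_\ell\ge\mu_0+\mu\omega_\ell$. Up to a negligible term, $\tr Z_\ell=(\tr Z-\mu)+\mu\omega_\ell$, and $\tr Z\ge\mu$. The first inequality now gives $\limsup\|\tr Z_\ell\|_\M\le\|\tr Z\|_\M$.
\end{proof}

For a positive definite $2\times2$ matrix $b$, let $\gamma_b(z)=\frac12\log(b^{-1}z\cdot z)$. Then $b:\na^2\gamma_b=2\pi\sqrt{\det b}\,\delta_0$, and on the unit circle
\begin{equation}\label{eq:circle}
\int_{S^1}b\na\gamma_b\cdot z=\int_{S^1}b\na\gamma_b\cdot\na\gamma_b=\int_{S^1}\frac1{b^{-1}z\cdot z}=2\pi\sqrt{\det b}.
\end{equation}
Fix a radial cutoff $\rho$ equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$, and set
\[
\Xi(b)=4\max_{|z|\le2}\big|b:\na^2\big((1-\rho)\gamma_b\big)\big| .
\]
This is a continuous function of $b$. We choose $\kappa$ so that
\begin{equation}\label{eq:kappa}
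\Xi(I)\,e^{-\kappa/4}\le\tfrac1{12}.
\end{equation}
From now on $C$ depends only on the Lagrangian \eqref{eq:model}.

The basic perturbation inserts a periodic array of thin tubes parallel to $e$. Across each tube, the function runs along a geodesic of the metric $h(s)ds^2$, parametrized by the logarithm of the distance to the axis.

\begin{prop}\label{prop:neck}
Let $v,q\in C^\infty(\T^3)$ and $\Lambda>0$. Define $\tau(x,t)$ by
\[
\tau(x,0)=v(x),\qquad \sqrt{h(\tau)}\,\dot\tau=q/\sqrt{h(v)},
\]
where the dot denotes $\p_t$, and put
\[
\tau_\Lambda=\tau(\cdot,\Lambda),\qquad \lambda=\frac{\Lambda q^2}{h(v)},\qquad \mu=\frac{\Xi(b(\tau_\Lambda))\,|q|}{\sqrt{h(v)h(\tau_\Lambda)}} .
\]
For small $\ell$ there are smooth functions $v_\ell$, equal to $v$ wherever $q=0$, and densities $\omega_\ell,\omega'_\ell$ such that, up to negligible terms,
\begin{enumerate}
\item $|f_k(v_\ell)-f_k(v)-q|\le\mu\,\omega_\ell(z)$,
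\item $T_k(v_\ell)-T_k(v)-\lambda P$ is divergence free,
\item $|\na(v_\ell-v)|^2\le C\lambda\,\omega'_\ell(z)$.
\end{enumerate}
Moreover $v_\ell-v$ is negligible. It equals $\tau_\Lambda-v$ where $z=0$, and it is $O(\ell^2)$ where $|z|\ge\frac14$.
\end{prop}

\begin{proof}
Put $c=\ell^2/2\pi$, $r_0=e^{-\Lambda/c}$, $t=c\log(1/|z|)$ and $\theta=z/|z|$. The constants in $O(\cdot)$ may depend on $v,q,\Lambda$, but not on $\ell$. Note that
\begin{equation}\label{eq:log}
\int_{\T^2\cap\{|z|\ge r_0\}}c\,|z|^{-2}dz\le2\pi\Lambda .
\end{equation}
We shall take $v_\ell(x)=U(x,z(x))$. The fast part of the operator $f_k$ is $\ell^{-2}\mathcal L$, where
\[
\mathcal LU=\dv_z(b(U)\na_zU)-\tfrac12b'(U)\na_zU\cdot\na_zU .
\]

\emph{Step 1: the profile.} For $r_0\le|z|\le\frac14$ let
\[
U_0=\tau(x,t)-c\,\dot\tau\,\gamma_{b(\tau)}(\theta)+c^2u_2(x,t,\theta),
\]
with a smooth $u_2$ to be chosen. Then
\begin{equation}\label{eq:grad}
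\na_zU_0=-c\,\dot\tau\,(\na\gamma_{b(\tau)})(z)+O(c^2/|z|).
\end{equation}
Since $|z|\p_{|z|}=-c\p_t$, the quantity $|z|^2\mathcal LU_0$ is a smooth function of $(x,t,\theta,c)$ that vanishes at $c=0$. Its term of order $c$ vanishes because $b:\na^2\gamma_b=0$ away from the origin. Its term of order $c^2$ is
\begin{equation}\label{eq:ode}
\p_\theta\big((b(\tau)\theta^\perp\cdot\theta^\perp)\,\p_\theta u_2\big)+F(x,t,\theta),
\end{equation}
with $F$ independent of $u_2$.

We compute the integral of $F$ over the circle. By \eqref{eq:circle} and \eqref{eq:grad}, the flux of $b(U_0)\na_zU_0$ through a circle about $0$ is $-2\pi c\,h(\tau)\dot\tau+O(c^2)$. Applying $-c\p_t$ to the flux, we see that the divergence term contributes $2\pi\p_t(h(\tau)\dot\tau)$. Further, $b'\na\gamma_b\cdot\na\gamma_b=\p_s\big[(b(s)^{-1}z\cdot z)^{-1}\big]$, whose integral over $S^1$ is $2\pi h'$. Therefore
\[
\int_{S^1}F=2\pi\Big(\p_t(h(\tau)\dot\tau)-\tfrac12h'(\tau)\dot\tau^2\Big)=2\pi\sqrt{h(\tau)}\ \p_t\big(\sqrt{h(\tau)}\,\dot\tau\big)=0 .
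\]
So there is a unique $u_2$ with mean zero in $\theta$ for which \eqref{eq:ode} vanishes, and it is smooth in all variables. With this choice $\mathcal LU_0=O(c^3/|z|^2)$.

\emph{Step 2: the two ends.} Let $w_b$ be the smooth function on $\T^2$ with $w_b(0)=0$ and
\[
b:\na^2\big(\rho(8\,\cdot)\gamma_b+w_b\big)=2\pi\sqrt{\det b}\,(\delta_0-1).
\]
Define
\begin{align*}
U_1&=v+\rho(8z)(U_0-v)-c\,\dot\tau(x,0)\,w_{b(v)}(z),\\
U&=\rho(z/r_0)\,\tau_\Lambda+(1-\rho(z/r_0))\,U_1 .
\end{align*}
Then $U$ is smooth on $\T^3\times\T^2$, and $U=v$ wherever $q=0$. Recall that $h(v)\dot\tau(x,0)=q$ and $2\pi c=\ell^2$.

For $|z|\ge\frac18$ we have $U=v-c\dot\tau(x,0)\big(\rho(8z)\gamma_{b(v)}+w_{b(v)}\big)+O(c^2)$ in $C^2$. Hence $\mathcal LU=\ell^2q+O(c^2)$ there.

For $2r_0\le|z|\le\frac18$ we have $U=U_0-c\dot\tau(x,0)w_{b(v)}$. Here $w_b=O(|z|)$ and $b:\na^2w_b=-2\pi\sqrt{\det b}$. Also $U-v=O(c/|z|)$ and $\na_z^jU_0=O(c/|z|^j)$ for $j=1,2$. Hence
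\[
\mathcal LU=\ell^2q+O(c^2/|z|+c^3/|z|^2).
\]

For $|z|\le2r_0$ put $z'=z/r_0$. In $C^2$ with respect to $z'$,
\[
U=\tau_\Lambda-c\,\dot\tau(x,\Lambda)\,\big((1-\rho)\gamma_{b(\tau_\Lambda)}\big)(z')+O(c^2).
\]
Choose a density $\omega_\ell$ with $\omega_\ell\ge1/(20r_0^2)$ on $\{|z|\le2r_0\}$. On this disc, $\ell^{-2}|\mathcal LU|\le\mu\omega_\ell+O(c/r_0^2)$.

By \eqref{eq:log}, the three regions together give
\begin{equation}\label{eq:fast}
|\ell^{-2}\mathcal LU-q|\le\mu\,\omega_\ell(z)\quad\text{up to a negligible term.}
\end{equation}

\emph{Step 3: slow derivatives.} From the formulas, for $j\le2$,
\begin{equation}\label{eq:slow}
\na_x^j(U-v)=O\big(\min\{1,c\log(2/|z|)\}\big),\qquad \na_x^j\na_zU=O(c/|z|),
\end{equation}
and $\na_zU=0$ for $|z|\le r_0$. So $\na_x^j(U-v)$ and $\ell^{-1}\na_x^j\na_zU$ are negligible. By the chain rule, up to negligible terms,
\[
f_k(v_\ell)=f_k(v)+\ell^{-2}\mathcal LU,\qquad |\na(v_\ell-v)|^2\le C\ell^{-2}|\na_zU|^2 .
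\]
Now (1) follows from \eqref{eq:fast}. Since $|\dot\tau|\le C|q|$, we have $|\na_zU|\le Cc|q|/|z|+O(c^2/|z|+c)$, and (3) follows from \eqref{eq:log}. The last two sentences of the proposition are clear from \eqref{eq:slow} and the construction.

\emph{Step 4: the stress.} In the coordinates $y$, up to a negligible term,
\[
T_k(v_\ell)-T_k(v)=\ell^{-2}\begin{pmatrix}T'&0\\0&L'\end{pmatrix},
\]
where $L'=b(U)\na_zU\cdot\na_zU$ and $T'=L'I-2b(U)\na_zU\otimes\na_zU$. By \eqref{eq:log} and \eqref{eq:slow}, Lemma \ref{lem:div} applies to the third column. By \eqref{eq:circle} and \eqref{eq:grad},
\[
\ell^{-2}\int_{\T^2}L'\,dz=\int_0^\Lambda h(\tau)\dot\tau^2dt+O(c)=\lambda+O(c).
\]
This column therefore produces the term $\lambda P$.

For constant $b$, the tensor $(b\na\gamma_b\cdot\na\gamma_b)I-2b\na\gamma_b\otimes\na\gamma_b$ is divergence free away from $0$ and homogeneous of degree $-2$. A closed one-form whose coefficients are homogeneous of degree $-2$ has a primitive homogeneous of degree $-1$, by Euler's identity. So each column of this tensor is $\na^\perp\psi_b$, with $\psi_b$ homogeneous of degree $-1$ and smooth in $b$. By \eqref{eq:grad}, the corresponding column of $\ell^{-2}T'$ differs from
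\[
\na_z^\perp\Big[\ell^{-2}c^2\dot\tau^2\,\psi_{b(\tau)}(z)\,\rho(8z)\big(1-\rho(z/r_0)\big)\Big]
\]
by $O(c^2/|z|^2+c/|z|)$ for $|z|\ge2r_0$, and by $O(c/r_0^2)$ for $|z|\le2r_0$. The difference is negligible. The displayed field has mean zero and satisfies the hypotheses of Lemma \ref{lem:div}. This proves (2).
\end{proof}

For a smooth $u\colon\T^3\to\R^n$ we measure the two defects by
\[
\mathsf F(u)=\sum_k\|f_k(u^k)\|_*,\qquad \mathsf S(u)=\inf\big\{\|E\|_*:\ E\text{ smooth},\ \dv(T(u)+E)=0\big\}.
\]
The next lemma reduces the first defect. It uses the freedom to choose between two planes, which is absent in dimension two.

\begin{lemma}\label{lem:pump}
For every smooth $u$ and every $\ep>0$ there is a smooth $\tilde u$ with $\|\tilde u-u\|_{L^1}\le\ep$ and
\[
\mathsf F(\tilde u)\le\tfrac12\mathsf F(u)+\ep,\qquad \mathsf S(\tilde u)\le\mathsf S(u)+C\mathsf F(u)+\ep,\qquad \big\||\na(\tilde u-u)|^2\big\|_\M\le C\mathsf F(u)+\ep .
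\]
\end{lemma}

\begin{proof}
It suffices to obtain these bounds with $C\ep$ in place of $\ep$. We treat each component $v=u^k$ separately and write $f=f_k(v)$. Divide $\T^3$ into congruent cubes $R$ with small side $d$ and centers $x_R$. We use only the cubes with $|f(x_R)|\ge\ep$. For small $d$ we have $|f|\le2|f(x_R)|$ on these, and $|f|\le2\ep$ on the others.

Let $\zeta_R\in C_c^\infty(R)$ take values in $[0,1]$ and equal $1$ at distance at least $d'$ from $\p R$, where $d'<d/4$. Choose the sign so that $\pm\cos v(x_R)\ge0$; then $h(v(x_R))\ge e^{\kappa/2}$. We apply Proposition \ref{prop:neck} with $q_R=-\zeta_Rf$. For $\Lambda_R$ we take the first positive time at which $\pm\cos\tau(x_R,t)=-1$. At that value of $\tau$ we have $b=I$ and $h=1$.

The number $\Lambda_R$ does not depend on $d'$, and $\Lambda_R|f(x_R)|\le C$. So the functions $\lambda_R,\mu_R$ of the proposition are supported in $R$ and bounded by $C|f|$. Since $\Lambda_R\le C/\ep$, the difference $\tau(x,\Lambda_R)-\tau(x_R,\Lambda_R)$ tends to zero with $d$, uniformly in $R$ and in $x\in\{\zeta_R=1\}$. By \eqref{eq:kappa} we can fix $d$ so small that
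\[
\mu_R\le\tfrac16|f|\qquad\text{on }\{\zeta_R=1\}.
\]
Consequently
\[
\Big|f+\sum_Rq_R\Big|+3\sum_R\mu_R\le\tfrac12|f|+2\ep+C\|f\|_\infty\sum_{\al=1}^3\be(x_\al),
\]
where $\be\colon\R/\mathbb Z\to[0,1]$ is smooth, equals $1$ within $d'$ of the grid points, and vanishes beyond $2d'$. By \eqref{eq:mikado}, $\|\be(x_\al)\|_*\to0$ as $d'\to0$. We fix $d'$ so that the last term has $*$-norm at most $\ep$.

The perturbations for different cubes have disjoint supports, so their effects on $f_k$ and $T_k$ add. Let $\tilde v-v$ be their sum. Choose the parameters $\ell_R$ small, one cube after another, and apply Lemma \ref{lem:osc} each time with the terms of all other cubes included in $\mu_0$. Parts (1) and (3) of Proposition \ref{prop:neck} give
\begin{gather*}
\|f_k(\tilde v)\|_*\le\Big\|\,\big|f+\textstyle\sum_Rq_R\big|+3\sum_R\mu_R\Big\|_*+\ep\le\tfrac12\|f\|_*+C\ep,\\
\big\||\na(\tilde v-v)|^2\big\|_\M\le C\big\|\textstyle\sum_R\lambda_R\big\|_\M+\ep\le C\|f\|_*+\ep .
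\end{gather*}
By part (2), $T_k(\tilde v)-T_k(v)$ is the sum of a divergence free field, a field bounded pointwise by $C|f|$, and a field of $*$-norm at most $\ep$. We can also arrange $\|\tilde v-v\|_{L^1}\le\ep$. Summing over $k$ finishes the proof.
\end{proof}

The second defect is removed by very long necks, which hardly affect the first.

\begin{lemma}\label{lem:stress}
For every smooth $u$ and every $\ep>0$ there is a smooth $\tilde u$ with $\|\tilde u-u\|_{L^1}\le\ep$ and
\[
\mathsf S(\tilde u)\le\ep,\qquad\mathsf F(\tilde u)\le\mathsf F(u)+\ep,\qquad \big\||\na(\tilde u-u)|^2\big\|_\M\le C\mathsf S(u)+\ep,
\]
such that $\tilde u^1$ has oscillation greater than $2\pi$ on every ball of radius $\ep$.
\end{lemma}

\begin{proof}
Again factors $C$ in front of $\ep$ do not matter in the estimates. Choose smooth $E$ and $Z$ with
\[
\dv(T(u)+E)=0,\qquad \dv Z=0,\qquad \Theta(Z)>5|E|,\qquad \|\tr Z\|_\M\le5\mathsf S(u)+\ep .
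\]
The strict inequality is achieved by adding a small constant multiple of $e_3\otimes e_3$ to $Z$. Then $\Theta(E+Z)>0$. By Lemma \ref{lem:cone}, the functions $\lambda_k=\lambda_k(E+Z)$ are smooth and positive. They satisfy $\sum\lambda_kP_k=E+Z$ and $\sum\lambda_k=\tr(E+Z)\le C\tr Z$.

Apply Proposition \ref{prop:neck} to each $u^k$, with the sign $+$, a large $\Lambda$, and $q=(\lambda_kh(u^k)/\Lambda)^{1/2}$. Then $\lambda=\lambda_k$, while $q$ and $\mu$ are uniformly $O(\Lambda^{-1/2})$. Moreover $\tau_\Lambda-u^k\ge C^{-1}\Lambda q$ tends to infinity uniformly as $\Lambda\to\infty$. We fix $\Lambda$ large and then take $\ell$ small.

By part (2), $T(\tilde u)$ differs from the divergence free field $T(u)+E+Z$ by a divergence free field and a field of arbitrarily small $*$-norm. This bounds $\mathsf S(\tilde u)$. Parts (1) and (3), with Lemma \ref{lem:osc}, bound $\mathsf F(\tilde u)$ and the Morrey norm, and the $L^1$ bound holds because $\tilde u^k-u^k$ is negligible. Finally, every ball of radius $\ep$ contains a point with $z=0$ and a point with $|z|\ge\frac14$ at distance $O(\ell)$ from each other. The values of $\tilde u^1$ at these points differ by more than $2\pi$.
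\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\delta>0$ and $\delta_i=(3/4)^i\delta$. Start from $u_0=0$, for which $\mathsf F(u_0)=\mathsf S(u_0)=0$. Suppose $u_i$ is smooth and both of its defects are at most $\delta_i$. Apply Lemma \ref{lem:pump} and then Lemma \ref{lem:stress}, with a parameter $\ep_i\le\min\{\delta_i/8,\,1/(i+1)\}$. We obtain a smooth $u_{i+1}$ with both defects at most $\delta_{i+1}$, and
\[
\big\||\na(u_{i+1}-u_i)|^2\big\|_\M\le C\delta_i,\qquad\|u_{i+1}-u_i\|_{L^1}\le2\ep_i .
\]
Hence $u_i$ converges strongly in $W^{1,2}$ to a map $u$ with $\||\na u|^2\|_\M\le C\delta$. Taking $\delta$ small gives the required Morrey bound.

The coefficients $a_k$ and $a_k'$ are bounded and continuous. So strong convergence gives $f_k(u_i^k)\to f_k(u^k)$ in distributions and $T(u_i)\to T(u)$ in $L^1$. The norm $\|\cdot\|_*$ dominates the $L^1$ norm, so $f_k(u^k)=0$ and $\dv T(u)=0$. By approximation the first equation holds for all test functions in $W^{1,2}\cap L^\infty$. Thus $\phi=(e^{iu^1},\dots,e^{iu^n})$ is a stationary solution.

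It remains to choose the $\ep_i$ so that the oscillations survive. For $i\ge1$, cover $\T^3$ by finitely many balls of radius $1/i$. Let $\mathcal O_i$ be the set of $w\in L^1(\T^3,\R^n)$ for which both $\{\cos w^1>\frac12\}$ and $\{\cos w^1<-\frac12\}$ meet each of these balls in positive measure. This set is open in $L^1$, and it contains $u_i$ by Lemma \ref{lem:stress}. Once $u_i$ has been constructed, we require the later parameters to be so small that $2\sum_{j\ge i}\ep_j$ is less than the $L^1$ distance from $u_i$ to the complement of $\mathcal O_i$. Then $u\in\mathcal O_i$ for every $i$. So $\cos u^1$ has essential oscillation at least $1$ on every nonempty open set, and $\phi$ has no continuous representative on any such set.
\end{proof}

\end{document}
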